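\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\End}{{\rm End}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fsl}{{\mathfrak{sl}}}

\begin{document}
\title[Weil classes for CM fields]{Weil classes for CM fields of degree at most ten from uniruled threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{14C25, 14C30, 14K22}

\begin{abstract}
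Let $F$ be a totally real field of degree $e$, $2\leq e\leq 5$, and set $K:=F(\sqrt{-3})$. Let $A$ be an abelian $2e$-fold with an action of $K$, on which $\QQ(\sqrt{-3})$ acts with signature $(2e-1,1)$. When $e=5$ assume that the discriminant is $-1$. Such varieties are parametrized by Shimura curves. The product of $A$ with two factors of CM type is an abelian $4e$-fold of Weil type for $K$. We prove that its Weil classes are algebraic. A parallel result holds for $K=F(\sqrt{-1})$ and $e\leq 3$.

Markman's theorem on abelian sixfolds concerns imaginary quadratic fields. Unless $A$ is of CM type, the classes treated here are not generated by divisors, Hodge classes of CM abelian varieties, and Weil classes of imaginary quadratic fields. The cycles come from rational curves on an elliptic threefold over $\PP^2$. Together with the Hodge conjecture for CM abelian varieties, they yield the Hodge conjecture for all products of such varieties $A$ with abelian varieties of CM type.
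\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Abelian varieties of Weil type for a CM field}
Let $K$ be a CM field of degree $2e$ with maximal totally real subfield $F$. A {\em $K$-abelian variety} is a complex abelian variety $Z$ with a unital embedding $K\rightarrow\End_\QQ(Z)$. Its {\em rank} is $r:=\dim_KH^1(Z,\QQ)$, so that $\dim Z=er$. We have the eigenspace decomposition
\[
H^1(Z,\CC)=\bigoplus_{\sigma:K\rightarrow\CC}H_\sigma(Z).
\]
We say that $Z$ is of {\em Weil type}, if $r=2n$ and $\dim H_\sigma(Z)^{1,0}=n$ for all $\sigma$. The sum of the lines $\wedge^{2n}H_\sigma(Z)$ is then the complexification of a $2e$-dimensional space of rational $(n,n)$-classes. These are the {\em Weil classes} of $Z$ \cite{W,D,MZ}.

Most results on their algebraicity concern the case $e=1$. After work of Schoen and Koike on the fields $\QQ(\sqrt{-3})$ and $\QQ(\sqrt{-1})$ \cite{S1,S2,K}, Markman treated fourfolds of discriminant $1$ \cite{M1} and then sixfolds of discriminant $-1$ \cite[Th. 1.5.1]{M2}, for all imaginary quadratic fields. The latter theorem settles all fourfolds. It is extended in \cite{O2} to the Hodge conjecture for the powers of these sixfolds, and for the powers of abelian varieties of dimension at most five with an action of an imaginary quadratic field. A proof for split eightfolds was announced in \cite{O3} and then withdrawn.

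Less is known when $e>1$. Schoen's cycles apply to certain generalized Prym varieties with an action of a cyclotomic field \cite{S1}. Markman extended his strategy to arbitrary CM fields \cite{M3}, subject to a semiregularity condition. The Hodge conjecture for abelian varieties of CM type was recently proved in \cite{O1} (see \cite{Mi} for an exposition). It accounts for a countable dense subset of each moduli space.

We prove the algebraicity of exceptional Weil classes along Shimura curves, for infinitely many CM fields of each of the degrees $4$, $6$, $8$, and $10$. There is no condition on the Galois group of $F$.

\subsection{Weil classes along Shimura curves}
Throughout the paper $(k,N)$ is one of the two pairs
\[
(\QQ(\sqrt{-3}),6),\qquad (\QQ(\sqrt{-1}),4).
\]
We regard $k$ as a subfield of $\CC$ and write $k=\QQ(\sqrt{-d})$, with $d=3$ or $1$. Its group of roots of unity is $\mu_N$. Given a $k$-abelian variety $A$, let $W(A)\subset H^1(A,k)$ be the eigenspace on which $k$ acts by scalar multiplication. The {\em signature} of $A$ is the pair of Hodge numbers $(h^{1,0},h^{0,1})$ of $W(A)_\CC$. A polarization compatible with $k$ makes $W(A)$ a hermitian space over $k$. The class of its determinant in $\QQ^\times/\Nm(k^\times)$ is the {\em discriminant} (Section \ref{sec-hermitian}).

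\begin{defi}
A $k$-abelian variety $A$ is {\em admissible}, if its signature is $(\dim A-1,1)$ and one of the following holds.
\begin{enumerate}
\item $\dim A<2N-2$.
\item $\dim A=2N-2$ and $A$ has a compatible polarization of discriminant $-1$.
\end{enumerate}
\end{defi}

Let $F$ be a totally real field of degree $e$ and set $K:=F\otimes_\QQ k$. Let $\Phi$ be the set of the $e$ embeddings $K\rightarrow\CC$ which restrict to the identity of $k$. Consider a $K$-abelian variety $A$ of rank $2$ and signature $(2e-1,1)$. There is then a {\em distinguished embedding} $\sigma_1\in\Phi$, such that $H_{\sigma_1}(A)$ has Hodge numbers $(1,1)$, while $H_\sigma(A)\subset H^{1,0}(A)$ for every other $\sigma\in\Phi$. Such a variety is admissible in the following cases.
\[
\begin{array}{c|c|c}
k & \mbox{every discriminant} & \mbox{discriminant } -1\\ \hline
\QQ(\sqrt{-3}) & e\leq 4 & e=5\\
\QQ(\sqrt{-1}) & e\leq 2 & e=3
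\end{array}
\]

Let $B$ be a $K$-abelian variety of rank $1$, such that $H_{\sigma_1}(B)$ has type $(1,0)$ and $H_\sigma(B)$ has type $(0,1)$ for every other $\sigma\in\Phi$. It is unique up to $K$-linear isogeny. Let $E$ be an elliptic curve with a $k$-action of signature $(0,1)$. Let $E_F$ be $E^e$ with the $K$-action given by $H^1(E_F,\QQ)=H^1(E,\QQ)\otimes_\QQ F$. Then $A\times B\times E_F$ is of Weil type for $K$, of rank $4$ and dimension $4e$. Denote by $\bar{A}$ the variety $A$ with the complex conjugate $K$-action.

\begin{thm}
\label{thm-main}
Let $A$ be an admissible $K$-abelian variety of rank $2$.
\begin{enumerate}
\item
\label{item-main-one}
The Weil classes of $A\times B\times E_F$ are algebraic.
\item
\label{item-main-two}
Let $A'$ be another admissible $K$-abelian variety of rank $2$ with the same distinguished embedding. Then the Weil classes of $A\times\bar{A}'$ are algebraic.
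\end{enumerate}
\end{thm}

For every $F$ in the range of the table, the first part applies to one-parameter families in the moduli space of polarized $K$-abelian varieties of Weil type and rank $4$, whatever the discriminant of the rank $4$ hermitian form over $K$ (Example \ref{example-curves}).

Assume that $e\geq 2$ and $A$ is not of CM type. Then the non-zero classes in part (\ref{item-main-one}) lie outside the algebra generated by pullbacks of divisor classes, of Hodge classes on CM abelian varieties, and of Weil classes for imaginary quadratic fields, in any dimension (Proposition \ref{prop-independence}). The proof of Theorem \ref{thm-main} uses neither \cite{M2} nor \cite{O1}.

\subsection{A uniruled threefold}
The geometric part of the proof does not involve $F$. Set $L:=W(E)$. If $A$ has signature $(p,1)$, then the subspace $\wedge^2W(A)\otimes L$ of $H^3(A\times E,k)$ has only the Hodge types $(2,1)$ and $(1,2)$. It is a half twist in the sense of van Geemen \cite{vG}. We verify the general Hodge conjecture for it.

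\begin{thm}
\label{thm-level-one}
Let $A$ be an admissible $k$-abelian variety. There exist an abelian variety $J$ and a morphism of Hodge structures
\[
\gamma:H^1(J,\QQ)(-1)\rightarrow H^3(A\times E,\QQ),
\]
induced by an algebraic cycle, such that the image of $\gamma\otimes k$ contains $\wedge^2W(A)\otimes L$.
\end{thm}

The period map of Deligne and Mostow \cite{DM} exhibits $A$ as an isogeny factor of the Jacobian of a cyclic cover $C$ of $\PP^1$. The space $\wedge^2W(C)\otimes L$ survives in a quotient of $C\times C\times E$, which we show to be uniruled. When $A$ acquires an action of $K$, the lines $\wedge^2H_\sigma(A)\otimes L$ and their conjugates span a Hodge substructure of CM type. It corresponds to a factor of $J$ isogenous to $B$. Thus a single family of threefolds produces cycles for infinitely many fields.

Quotients of powers of a cyclic cover, which map to a symmetric power of the base, are the setting of Schoen's construction \cite{S1}. Theorem \ref{thm-level-one} is also related to Voisin's conjecture on skew-symmetric zero-cycles \cite{V}, which was studied for $K3$ surfaces with an automorphism of order three in \cite{BL}.

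\subsection{The Hodge conjecture for products}
The results of this subsection use the theorem that every Hodge class on a complex abelian variety of CM type is algebraic \cite[Th. 1.1]{O1}.

\begin{thm}
\label{thm-products}
Fix $k$. For $1\leq i\leq s$, let $F_i$ be a totally real field and $A_i$ an admissible $(F_i\otimes k)$-abelian variety of rank $2$. Let $M$ be an abelian variety of CM type. Then the Hodge conjecture holds for $A_1^{m_1}\times\cdots\times A_s^{m_s}\times M$, for all $m_1,\dots,m_s\geq 0$.
\end{thm}

\begin{cor}
\label{cor-examples}
\begin{enumerate}
\item
\label{item-sixfolds}
Let $K$ be a biquadratic CM field containing $k$, and let $k'$ be its other imaginary quadratic subfield. Let $A$ be a $K$-abelian fourfold on which $k$ acts with signature $(3,1)$, and let $E'$ be an elliptic curve with complex multiplication by $k'$. Then the Hodge conjecture holds for the sixfold $A\times E\times E'$ and its powers.
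\item
\label{item-tenfolds}
Let $K_0\neq\QQ(\sqrt{-3})$ be an imaginary quadratic field. For each discriminant there is a one-parameter family of polarized abelian tenfolds of Weil type for $K_0$, with algebraic Weil classes, whose very general member has a simple factor of dimension $8$ which is not of CM type.
\end{enumerate}
\end{cor}

In part (\ref{item-sixfolds}) the variety $B$ is isogenous to $(E')^2$, and the classes of Theorem \ref{thm-main} already appear in $H^4(A\times E\times E',\QQ)$.

One would like to treat every abelian variety of Weil type, and we do not achieve this. For $K$ of degree $2e$ the moduli space in rank $4$ has dimension $4e$, while Theorem \ref{thm-main} applies to a countable union of curves and surfaces in it. Nor do we treat the general sixfold of discriminant other than $-1$. To handle an admissible factor of rank $r\geq 3$ by our method, one would need the analogue of Theorem \ref{thm-level-one} for $\wedge^rW(A)\otimes L^{\otimes(r-1)}$, which we have not proved.

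\subsection{Organization of the paper}
Section \ref{sec-preliminaries} contains conventions on correspondences and hermitian forms, and the computation of the Hodge group in rank $2$. In Section \ref{sec-covers} we realize every admissible variety as a factor of the Jacobian of a cyclic cover. In Section \ref{sec-threefold} we construct the uniruled threefold and prove Theorem \ref{thm-level-one}. The remaining statements are proved in Section \ref{sec-weil}.

\section{Abelian varieties with an action of a CM field}
\label{sec-preliminaries}
In Section \ref{sec-maps} we list the facts about correspondences that we need. In Section \ref{sec-hermitian} we describe the families to which Theorem \ref{thm-main} applies. In Section \ref{sec-hodge-group} we compute the derived Hodge group of their members.

\subsection{Algebraic maps}
\label{sec-maps}
A class in the complex cohomology of a smooth projective variety is called {\em algebraic}, if it is a $\CC$-linear combination of classes of subvarieties. A rational class with this property is a $\QQ$-linear combination of such classes. A linear map between cohomology groups is {\em algebraic}, if it is induced by an algebraic class on the product. Algebraic maps take algebraic classes to algebraic classes. They are closed under linear combinations, composition, and external products. We will use two standard facts.
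\begin{enumerate}
\item[(a)] A surjective morphism of polarizable rational Hodge structures has a section.
\item[(b)] If $X$ is a curve or an abelian variety, then every morphism of rational Hodge structures $H^1(X,\QQ)\rightarrow H^1(Y,\QQ)$ is algebraic.
\end{enumerate}
For an abelian variety $X$, a multiple of the morphism in (b) is the pullback by a morphism $Y\rightarrow X$. The case of a curve reduces to that of its Jacobian by means of the Poincar\'{e} divisor.

\subsection{Hermitian forms}
\label{sec-hermitian}
A polarization of a $K$-abelian variety $A$ is {\em compatible}, if its Rosati involution restricts to $K$ as complex conjugation. Equivalently, the associated alternating form $\psi$ on $H^1(A,\QQ)$ pairs $H_\sigma(A)$ only with $H_{\bar{\sigma}}(A)$. Compatible polarizations exist. Indeed, start with any polarization and retain only its components on the products $H_\sigma\times H_{\bar{\sigma}}$. The result is rational. It is a polarization, being the average of the original form over the compact group of elements $a\in K\otimes\RR$ with $a\bar{a}=1$.

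When $K=k$ we endow $W(A)$ with the $k$-valued hermitian form
\[
h(x,y):=\sqrt{-d}\,\psi(x,\bar{y}).
\]
We choose the sign of $\psi$ so that $h$ is positive definite on $W(A)^{1,0}$. It is then negative definite on $W(A)^{0,1}$, and the two subspaces are orthogonal. In signature $(p,1)$ the Hodge structure is thus determined by a negative line in $W(A)_\CC$. The map $w\mapsto w+\bar{w}$ identifies $W(A)$ with $H^1(A,\QQ)$.

By Landherr's theorem, a non-degenerate hermitian space over a CM field is determined up to isometry by its rank, its signatures, and its determinant modulo norms \cite[Prop. 4.1]{D}.

\begin{example}
\label{example-curves}
Set $K:=F\otimes k$ and choose $\sigma_1\in\Phi$. Let $\delta\in F$ be negative at $\sigma_1$ and positive at the other real places. Consider the hermitian plane $V:=\langle 1,\delta\rangle$ over $K$. The negative lines in $V\otimes_{K,\sigma_1}\CC$ form a disc. Each of them defines, up to isogeny, a polarized $K$-abelian variety $A$ of rank $2$ and signature $(2e-1,1)$. Only countably many of these are of CM type.

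The hermitian form over $k$ is the trace from $K$ to $k$ of that of $V$. Its determinant, in the basis obtained from a basis of $F$ over $\QQ$, is $\Nm_{F/\QQ}(\delta)$ times a square. Write $\Nm_{F/\QQ}(\delta)=-m$, with $m>0$. If $e$ is odd, then replacing $\delta$ by $m\delta$ yields discriminant $-1$. Hence admissible families exist for every field $F$ in the range of the table.

Suitable polarizations of $B$ and $E_F$ give hermitian lines $\langle b\rangle$ and $\langle c\rangle$ over $K$, where $c$ is an arbitrary totally negative element of $F$. The determinant $\delta bc$ of $A\times B\times E_F$ is thus an arbitrary totally positive element. By Landherr's theorem, we obtain every hermitian space of rank $4$ over $K$ all of whose signatures are $(2,2)$.
\end{example}

\subsection{The Hodge group in rank two}
\label{sec-hodge-group}
Let $z\in U(1)$ act on $H^{p,q}$ by $z^{p-q}$. The {\em Hodge group} of $A$ is the smallest algebraic subgroup of $GL(H^1(A,\QQ))$ whose real points contain this circle. It is connected and reductive, and it fixes all Hodge classes on the powers of $A$. It is commutative, if and only if $A$ is of CM type.

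\begin{lem}
\label{lemma-hodge-group}
Let $A$ be a $K$-abelian variety of rank $2$ and signature $(2e-1,1)$, which is not of CM type. Let $\fs$ be the derived Lie algebra of its Hodge group. Then
\[
\fs_\CC=\bigoplus_{\sigma\in\Phi}\fsl(H_\sigma(A)),
\]
where $\fsl(H_\sigma(A))$ acts on $H_{\bar{\sigma}}(A)$ by the dual representation. In particular, $\fs$ is simple over $\QQ$ with centroid $F$. If $e\geq 2$, then $\End_\QQ(A)=K$.
\end{lem}

\begin{proof}
The Lie algebra $\fg$ of the Hodge group commutes with $K$ and preserves a compatible polarization. So $\fg_\CC\subset\oplus_{\sigma\in\Phi}\mathfrak{gl}(H_\sigma)$. If the circle acted trivially on $\fg_\CC$, then it would lie in the center of the Hodge group, and the latter would be commutative by minimality. The only weight spaces of non-zero weight in $\oplus_{\sigma\in\Phi}\mathfrak{gl}(H_\sigma)$ are the two root lines of $\fsl(H_{\sigma_1})$, and complex conjugation exchanges them. Hence $\fg_\CC$ contains both, and so it contains $\fsl(H_{\sigma_1})$. The group ${\rm Aut}(\CC)$ preserves $\fg_\CC$ and permutes the pairs $\{\sigma,\bar{\sigma}\}$ transitively. The description of $\fs$ follows.

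An endomorphism $u$ of $A$ commutes with $\fs$. It thus preserves each $H_\sigma\oplus H_{\bar{\sigma}}$ and commutes with $F$. Write $u=u_++u_-$ in $\End_\QQ(A)$, where $u_+$ commutes and $u_-$ anti-commutes with $\sqrt{-d}$. Then $u_+$ is a scalar on each $H_\sigma$, and so it belongs to $K$. If $e\geq 2$, choose $\sigma_2\in\Phi\setminus\{\sigma_1\}$. The endomorphism $u_-$ maps $H_{\sigma_2}\subset H^{1,0}$ to $H_{\bar{\sigma}_2}\subset H^{0,1}$, and so it vanishes on $H_{\sigma_2}$. Being rational, it vanishes on every $H_\sigma$.
\end{proof}

\section{Cyclic covers of the projective line}
\label{sec-covers}
In Section \ref{sec-eigenspace} we recall the hermitian space and the period map of the Deligne--Mostow family with $2N$ equal weights. In Section \ref{sec-factor} we show that every admissible variety occurs in a smooth member of this family.

\subsection{An eigenspace of signature $(2N-3,1)$}
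\label{sec-eigenspace}
Let $a_1,\dots,a_{2N}$ be distinct complex numbers. Let $C$ be the smooth projective curve with affine equation
\begin{equation}
\label{eq-C}
z^N=f(t):=\prod_{i=1}^{2N}(t-a_i).
\end{equation}
Let $\zeta\in\mu_N$ act by $(t,z)\mapsto(t,\zeta z)$, and let $W(C)\subset H^1(C,k)$ be the subspace on which $\zeta^*$ is multiplication by $\zeta$. It has dimension $2N-2$. Its complexification is spanned by the holomorphic forms $t^jdt/z^{N-1}$, $0\leq j\leq 2N-4$, and the conjugate of the holomorphic form $dt/z$. So the hermitian form $h(x,y):=\sqrt{-d}\int_Cx\wedge\bar{y}$ on $W(C)$ has signature $(2N-3,1)$.

\begin{lem}
\label{lemma-discriminant}
The discriminant of $W(C)$ is $-1$.
\end{lem}

\begin{proof}
Join $a_i$ to $a_{i+1}$ by a chain of arcs. The differences of consecutive lifts of the arcs are integral cycles. Their projections to the eigenspace give vectors $u_1,\dots,u_{2N-1}$ in $W(C)$, whose Gram matrix is computed in \cite[Th. 4.1]{Mc}. It is tridiagonal. The entries adjacent to the diagonal have a common absolute value $b>0$, and the diagonal entries are all equal, with absolute value $2b\cos(\pi/N)$. Note that $b^2$ is a norm from $k$. The three-term recursion for tridiagonal determinants shows that the Gram determinant of the first $2N-2$ vectors is
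\[
b^{2N-2}\,\frac{\sin((2N-1)\pi/N)}{\sin(\pi/N)}=-(b^2)^{N-1}.
\]
These vectors thus form a basis, and its Gram determinant is $-1$ modulo norms.
\end{proof}

Fix one such curve $C_0$. For nearby branch points we identify $W(C)$ with $W(C_0)$ by parallel transport. The line spanned by $dt/z$ is the Deligne--Mostow period point for the weights $(1/N,\dots,1/N)$, whose sum is $2$. The period map is a local biholomorphism from the moduli space of $2N$ points on $\PP^1$ to a ball of dimension $2N-3$ \cite[Prop. 3.9]{DM}. Consequently, the lines $W(C)^{0,1}$ fill a non-empty open subset $\Omega$ of the space of negative lines in $W(C_0)_\CC$.

\subsection{Admissible varieties as factors of Jacobians}
\label{sec-factor}

\begin{prop}
\label{prop-factor}
Let $A$ be an admissible $k$-abelian variety. There exist a curve $C$ as in (\ref{eq-C}) and an algebraic morphism of rational Hodge structures $\pi:H^1(C,\QQ)\rightarrow H^1(A,\QQ)$, which maps $W(C)$ onto $W(A)$.
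\end{prop}

\begin{proof}
The determinant of $W(A)$ is negative. If $\dim A<2N-2$, we can thus choose a positive definite hermitian space $W'$ of rank $2N-2-\dim A$, such that $W(A)\oplus W'$ has discriminant $-1$. If $\dim A=2N-2$, use the polarization of discriminant $-1$ and set $W':=0$. Lemma \ref{lemma-discriminant} and Landherr's theorem provide an isometry
\[
j:W(A)\oplus W'\rightarrow W(C_0).
\]
The real unitary group of $W(C_0)$ acts transitively on negative lines. Its rational points are dense, as one sees using the Cayley transform. Composing $j$ with a rational isometry, we may assume that $j(W(A)^{0,1})$ belongs to $\Omega$. It is then equal to $W(C)^{0,1}$ for some curve $C$.

The orthogonal projection $W(C)\rightarrow W(A)$ now preserves the Hodge decompositions. Together with its conjugate, and with the zero map on the other eigenspaces of $\mu_N$, it defines a morphism $\pi$ of rational Hodge structures. It is algebraic by fact (b).
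\end{proof}

\section{An elliptic threefold over the plane}
\label{sec-threefold}
In Section \ref{sec-uniruled} we define a quotient of $C\times C\times E$ and prove that it is uniruled. In Section \ref{sec-third-cohomology} we deduce Theorem \ref{thm-level-one}.

\subsection{A quotient of $C\times C\times E$}
\label{sec-uniruled}
The curve $E$ matters only up to $k$-linear isogeny. We use the model
\[
y^2=x^3+1\ \ \mbox{if}\ N=6,\qquad y^2=x^3+x\ \ \mbox{if}\ N=4,
\]
with $\zeta\in\mu_N$ acting by $(x,y)\mapsto(\zeta^2x,\zeta^3y)$. Then $\zeta^*(dx/y)=\zeta^{-1}dx/y$. The line $L=W(E)$, on which $\zeta^*$ acts by $\zeta$, thus has type $(0,1)$ as required.

Set $T:=C\times C\times E$. Let $G$ be the group of automorphisms of $T$ generated by the transposition of the first two factors and by
\[
\{(\zeta_1,\zeta_2,\zeta_3)\in\mu_N^3\ :\ \zeta_1\zeta_2\zeta_3=1\}.
\]
Its order is $2N^2$. The displayed subgroup acts trivially on $W(C)\otimes W(C)\otimes L$. The transposition acts on $H^1(C)\otimes H^1(C)$ by $\alpha\otimes\beta\mapsto-\beta\otimes\alpha$. Identifying $\wedge^2W(C)$ with the space of alternating tensors, we get
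\begin{equation}
\label{eq-invariants}
\wedge^2W(C)\otimes L\ \subset\ H^3(T,k)^G.
\end{equation}

\begin{prop}
\label{prop-uniruled}
The threefold $T/G$ is uniruled.
\end{prop}

\begin{proof}
\underline{Step 1:} We find a birational model. Denote the coordinates on the factors of $T$ by $(t_1,z_1)$, $(t_2,z_2)$, and $(x,y)$. The rational functions
\[
u_1:=t_1+t_2,\qquad u_2:=t_1t_2,\qquad \xi:=(z_1z_2)^2x,\qquad \eta:=(z_1z_2)^3y
\]
are $G$-invariant. We have $(z_1z_2)^N=f(t_1)f(t_2)=g(1,u_1,u_2)$, where
\[
g(u_0,u_1,u_2):=\prod_{i=1}^{2N}(a_i^2u_0-a_iu_1+u_2)
\]
is the equation of $2N$ distinct lines in $\PP^2$. Hence
\begin{equation}
\label{eq-weierstrass}
\eta^2=\xi^3+g\ \ \mbox{if}\ N=6,\qquad \eta^2=\xi^3+g\xi\ \ \mbox{if}\ N=4.
\end{equation}
A general solution $(u_1,u_2,\xi,\eta)$ of (\ref{eq-weierstrass}) has $2N^2$ preimages in $T$. Indeed, there are two choices of $(t_1,t_2)$, then $N^2$ choices of $(z_1,z_2)$, and these determine $(x,y)$. So $T/G$ is birational to the hypersurface (\ref{eq-weierstrass}).

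\underline{Step 2:} Set $\mathcal{L}:=\OO_{\PP^2}(2)$. Then $g$ is a section of $\mathcal{L}^N$, and (\ref{eq-weierstrass}) defines a Weierstrass fibration $p:Y\rightarrow\PP^2$ with fundamental line bundle $\mathcal{L}$. The threefold $Y$ is a hypersurface in a $\PP^2$-bundle over $\PP^2$. By adjunction, its dualizing sheaf is
\[
\omega_Y\cong p^*(\omega_{\PP^2}\otimes\mathcal{L})\cong p^*\OO_{\PP^2}(-1).
\]
The morphism $p$ is smooth outside the curve $\{g=\xi=\eta=0\}$. So the singular locus of $Y$ has dimension at most $1$.

Fix a smooth point of $Y$. The intersection $\Gamma$ of two general sufficiently ample divisors through it is an irreducible curve, which avoids the singular locus and is not contracted by $p$. Let $Y'\rightarrow Y$ be a resolution which is an isomorphism over the smooth locus. Then $\Gamma$ lifts to $Y'$ and
\[
K_{Y'}\cdot\Gamma=-\deg\left(p^*\OO_{\PP^2}(1)|_\Gamma\right)<0.
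\]
A smooth complex projective variety is uniruled, if every point of a dense open subset lies on an irreducible curve of negative canonical degree \cite[Th. 1]{MM}. Hence $Y'$ is uniruled, and so is $T/G$.
\end{proof}

\subsection{The third cohomology}
\label{sec-third-cohomology}
The next lemma is well known. Its proof is the one used by Conte and Murre for fourfolds \cite{CM}.

\begin{lem}
\label{lemma-uniruled}
Let $X$ be a smooth projective uniruled threefold. There exist an abelian variety $J$ and a surjective algebraic morphism $H^1(J,\QQ)(-1)\rightarrow H^3(X,\QQ)$.
\end{lem}

\begin{proof}
Choose a dominant rational map $S\times\PP^1\dashrightarrow X$, where $S$ is a smooth projective surface. Resolve it by blowing up points and smooth curves $D_1,\dots,D_m$, to obtain a surjective morphism $X'\rightarrow X$. Push-forward maps $H^3(X',\QQ)$ onto $H^3(X,\QQ)$. The K\"{u}nneth and blow-up formulas give an isomorphism
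\[
H^3(S)\oplus H^1(S)(-1)\oplus\bigoplus_{i=1}^mH^1(D_i)(-1)\rightarrow H^3(X'),
\]
which is algebraic. Cup product with an ample class maps $H^1(S)(-1)$ onto $H^3(S)$. We may thus take $J$ to be the product of two copies of the Albanese variety of $S$ and the Jacobians of the $D_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-level-one}]
Choose $C$ and $\pi$ as in Proposition \ref{prop-factor}. Let $\nu:X\rightarrow T/G$ be a resolution of singularities. Choose a smooth projective $T'$ with a birational morphism $b:T'\rightarrow T$ and a morphism $q:T'\rightarrow X$ over $T/G$. Every $G$-invariant class $\alpha\in H^3(T,\QQ)$ is the pullback of a class $\alpha_0\in H^3(T/G,\QQ)$, and
\[
b_*q^*(\nu^*\alpha_0)=b_*b^*\alpha=\alpha.
\]
So the image of the algebraic map $b_*q^*:H^3(X,\QQ)\rightarrow H^3(T,\QQ)$ contains $H^3(T,\QQ)^G$.

The threefold $X$ is uniruled, by Proposition \ref{prop-uniruled}. Let $J$ be as in Lemma \ref{lemma-uniruled} and let $\gamma$ be the composition
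\[
H^1(J)(-1)\rightarrow H^3(X)\rightarrow H^3(T)\rightarrow H^3(A\times A\times E)\rightarrow H^3(A\times E).
\]
The third arrow is the external product of two copies of a cycle inducing $\pi$ with the diagonal of $E$. The fourth is the restriction to the diagonal of $A\times A$. For $\alpha,\beta\in W(C)$ and $\lambda\in L$, the last two arrows take $(\alpha\otimes\beta-\beta\otimes\alpha)\otimes\lambda$ to $2(\pi(\alpha)\wedge\pi(\beta))\otimes\lambda$. The theorem now follows from (\ref{eq-invariants}) and the equality $\pi(W(C))=W(A)$.
\end{proof}

\section{Algebraicity of the Weil classes}
\label{sec-weil}
In Section \ref{sec-proof-main} we prove Theorem \ref{thm-main}. In Section \ref{sec-proof-products} we prove Theorem \ref{thm-products} and its corollary. In Section \ref{sec-independence} we compare our classes with the Weil classes of imaginary quadratic fields.

\subsection{Proof of Theorem \ref{thm-main}}
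\label{sec-proof-main}
Given an embedding $\sigma$ of $K$, we write $H_\sigma(E)$ for the eigenline of its restriction to $k$.

\begin{prop}
\label{prop-line}
Let $A$ be an admissible $K$-abelian variety of rank $2$. For every $\sigma:K\rightarrow\CC$, the line
\[
\wedge^2H_\sigma(A)\otimes H_\sigma(B)\otimes H_\sigma(E)\ \subset\ H^4(A\times B\times E,\CC)
\]
consists of algebraic classes.
\end{prop}

\begin{proof}
Set $R_\sigma:=\wedge^2H_\sigma(A)\otimes H_\sigma(E)$. The action of ${\rm Aut}(\CC)$ on the coefficients permutes these lines as it permutes the embeddings. So their sum is the complexification of a rational Hodge substructure $R$ of $H^3(A\times E,\QQ)$. For the same reason, letting $K$ act on $R_\sigma$ through $\bar{\sigma}$ defines a $K$-vector space structure on $R$, of dimension $1$.

The line $R_{\sigma_1}$ has type $(1,2)$, and $R_\sigma$ has type $(2,1)$ for every other $\sigma\in\Phi$. The $\sigma$-eigenline of $R(1)$ is $R_{\bar{\sigma}}(1)$. It has type $(1,0)$ for $\sigma=\sigma_1$ and type $(0,1)$ for every other $\sigma\in\Phi$. These are the types of $H_\sigma(B)$. Hence there is an isomorphism of rational Hodge structures
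\[
\beta:H^1(B,\QQ)(-1)\rightarrow R,\qquad \beta(H_{\bar{\sigma}}(B))=R_\sigma.
\]

We claim that $\beta$ is algebraic. For $\sigma\in\Phi$, the line $R_\sigma$ lies in the complexification of $\wedge^2W(A)\otimes L$. So $R$ is contained in the image of the map $\gamma$ of Theorem \ref{thm-level-one}. By fact (a), $\beta=\gamma\circ s$ for some morphism of Hodge structures $s:H^1(B,\QQ)\rightarrow H^1(J,\QQ)$. The latter is algebraic by fact (b), and the claim follows.

The sum of the lines $H_\sigma(B)\otimes H_{\bar{\sigma}}(B)$ in $H^2(B\times B,\CC)$ is defined over $\QQ$ and has type $(1,1)$. Each of them is thus algebraic, by the Lefschetz $(1,1)$ theorem. Applying $id\otimes\beta$, we conclude that $H_\sigma(B)\otimes R_\sigma$ is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
(\ref{item-main-one})
The line $H_\sigma(E_F)$ is the image of $H_\sigma(E)$ under a complex linear combination of the pullbacks by the $e$ projections $E_F\rightarrow E$. Proposition \ref{prop-line} thus implies that
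\[
\wedge^4H_\sigma(A\times B\times E_F)=\wedge^2H_\sigma(A)\otimes H_\sigma(B)\otimes H_\sigma(E_F)
\]
is algebraic, for every $\sigma$.

(\ref{item-main-two})
Choose generators $\alpha$ of $\wedge^2H_\sigma(A)$, $\alpha'$ of $\wedge^2H_{\bar{\sigma}}(A')$, $v$ of $H_\sigma(B)$, and $\lambda$ of $H_\sigma(E)$. The classes $\alpha\otimes v\otimes\lambda$ and $\alpha'\otimes\bar{v}\otimes\bar{\lambda}$ are algebraic, by Proposition \ref{prop-line}. Let $\theta$ be an ample class on $B$. Pull the two classes back to $A\times A'\times B\times E$, multiply their product by $\theta^{e-1}$, and push forward to $A\times A'$. Up to sign, the result is
\[
\left(\int_Bv\wedge\bar{v}\wedge\theta^{e-1}\right)\left(\int_E\lambda\wedge\bar{\lambda}\right)\alpha\otimes\alpha'.
\]
Both integrals are non-zero, by the Hodge--Riemann relations, since $v$ and $\lambda$ have pure Hodge type. Finally, $\alpha\otimes\alpha'$ spans $\wedge^4H_\sigma(A\times\bar{A}')$.
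\end{proof}

\subsection{Products with abelian varieties of CM type}
\label{sec-proof-products}
The passage from determinant lines to all Hodge classes follows the method of \cite[Sec. 2]{O2}. Say that a complex cohomology class is {\em of CM origin}, if it is a sum of images, under algebraic maps, of cohomology classes of abelian varieties of CM type (a point is allowed). Such classes are closed under algebraic maps and cup products.

A rational Hodge class $\alpha\in H^{2p}(Z,\QQ)$ of CM origin is algebraic. Indeed, there are finitely many abelian varieties $M_i$ of CM type and a morphism of rational Hodge structures
\[
\bigoplus_iH^{2p-2j_i}(M_i,\QQ)(-j_i)\rightarrow H^{2p}(Z,\QQ),
\]
induced by cycles, whose image contains $\alpha$. Lift $\alpha$ to a Hodge class, using fact (a), and apply \cite[Th. 1.1]{O1}.

\begin{proof}[Proof of Theorem \ref{thm-products}]
We may assume that the $A_i$ are pairwise non-isogenous and that none is of CM type. Set $K_i:=F_i\otimes k$ and let $\Phi_i$ be its set of embeddings extending that of $k$. Let $\fs_i$ and $\fs$ be the derived Lie algebras of the Hodge groups of $A_i$ and of $A_1\times\cdots\times A_s\times M$.

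\underline{Step 1:} We prove that $\fs=\oplus_i\fs_i$. The algebra $\fs$ acts trivially on $H^1(M)$ and surjects onto each of the simple Lie algebras $\fs_i$. Suppose that it is a proper subalgebra of their sum. By Goursat's lemma, its image in $\fs_i\oplus\fs_j$ is then the graph of an isomorphism $\varphi$, for some $i\neq j$. The circle normalizes $\fs$, and so $\varphi$ is an isomorphism of Hodge structures.

The isomorphism $\varphi$ identifies the centroids $F_i$ and $F_j$ with one field $F$, and hence $K_i$ and $K_j$ with $K:=F\otimes k$. It matches the distinguished embeddings, as these index the only simple summands on which the circle acts non-trivially. Both $H^1(A_i,\QQ)$ and $H^1(A_j,\QQ)$ are non-trivial representations of $\fs_i\otimes_FK\cong\fsl_2(K)$ of dimension $2$ over $K$. Choose a $K$-linear isomorphism between these representations. The two circle actions on $H_\sigma$ then induce the same action on $\fsl(H_\sigma)$, and so they differ by a character. They have the same weights, namely $(1,-1)$ at the distinguished embedding and $(1,1)$ at the others in $\Phi_i$. So the character is trivial. Thus $A_i$ and $A_j$ are isogenous, a contradiction.

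\underline{Step 2:} Set $Z:=A_1^{m_1}\times\cdots\times A_s^{m_s}\times M$. By Step 1 and Lemma \ref{lemma-hodge-group}, the Hodge classes of $Z$ are invariant under
\[
\prod_{i=1}^s\ \prod_{\sigma\in\Phi_i}SL(H_\sigma(A_i)).
\]
As a representation of this group, $H^1(Z,\CC)$ is the sum of the trivial representation $H^1(M,\CC)$ and copies of the standard representations of the factors. The invariants of $SL_2$ in a tensor power of its standard representation are spanned by products of invariants of degree $2$. Hence the invariant subalgebra of $\wedge^*H^1(Z,\CC)$ is generated by $H^1(M,\CC)$ and by the invariants of degree $2$.

The latter are spanned by classes from $M$ and by lines of two kinds. A line of the first kind pairs a copy of $H_\sigma(A_i)$ with a copy of $H_{\bar{\sigma}}(A_i)$. It is obtained from a polarization by a complex linear combination of pullbacks by homomorphisms, and so it is algebraic. A line of the second kind is $\wedge^2H_\sigma(A_i)$, in the cohomology of one copy of $A_i$ or of a product of two copies. In the case of two copies it is the image of the line on one copy under $a^*-p_1^*-p_2^*$, where $a$ is the addition and $p_1$, $p_2$ are the projections.

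A generator of the line in Proposition \ref{prop-line} defines an algebraic map from the cohomology of $B\times E$ onto $\wedge^2H_\sigma(A)$, by Poincar\'{e} duality. So the lines of the second kind are of CM origin. We conclude that every Hodge class on $Z$ is of CM origin, and hence algebraic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-examples}]
Part (\ref{item-sixfolds}) is the case $e=2$ of Theorem \ref{thm-products}.

(\ref{item-tenfolds}) Write $K_0=\QQ(\sqrt{-d_0})$ and take $k=\QQ(\sqrt{-3})$. Let $F$ be a totally real quartic field containing $\sqrt{3d_0}$. Then $K=F\otimes k$ contains $K_0$. Two of the four embeddings in $\Phi$ restrict to each embedding of $K_0$. Let $A$ vary in a family of Example \ref{example-curves}. The eigenspace of $K_0$ for the restriction of $\sigma_1$ has Hodge numbers
\[
(1,1)+(2,0)+(0,2)+(0,2)=(3,5).
\]
So $A\times E_0^2$ is of Weil type for $K_0$, for a suitable elliptic curve $E_0$ with a $K_0$-action. Rescaling the polarization of one factor $E_0$ by positive rational numbers, we obtain every discriminant of a form of signature $(5,5)$. The Weil classes are algebraic, by Theorem \ref{thm-products}. The very general $A$ is not of CM type, and so it is simple, by Lemma \ref{lemma-hodge-group}.
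\end{proof}

\subsection{Comparison with Weil classes for imaginary quadratic fields}
\label{sec-independence}
Given an abelian variety $Z$, let $\mathcal{R}(Z)\subset H^*(Z,\CC)$ be the subalgebra generated by the pullbacks, under all homomorphisms $Z\rightarrow Z'$, of the following classes: divisor classes, Hodge classes on a variety $Z'$ of CM type, and Weil classes on a variety $Z'$ of Weil type for an imaginary quadratic field.

\begin{prop}
\label{prop-independence}
Let $A$ be as in Lemma \ref{lemma-hodge-group}, with $e\geq 2$. No non-zero Weil class of the $K$-abelian variety $Z:=A\times B\times E_F$ belongs to $\mathcal{R}(Z)$.
\end{prop}

\begin{proof}
Let $\mathcal{C}$ be the class of abelian varieties isogenous to $A^m\times M$, with $m\geq 0$ and $M$ of CM type. A homomorphism $Z\rightarrow Z'$ factors through the largest abelian subvariety of $Z'$ which belongs to $\mathcal{C}$. That subvariety is stable under all endomorphisms of $Z'$, and Weil classes restrict to zero on it, unless it is equal to $Z'$. So it suffices to use varieties $Z'$ in $\mathcal{C}$ in the definition of $\mathcal{R}(Z)$.

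Choose $\sigma_2\in\Phi\setminus\{\sigma_1\}$. Let $\epsilon$ act by $\sqrt{-1}$ on $H_{\sigma_1}(A)$ and $H_{\sigma_2}(A)$, by $-\sqrt{-1}$ on their conjugates, and as the identity on the other $H_\sigma(A)$ and on $H^1(M,\CC)$. Since $\End_\QQ(A)=K$, we get an automorphism of the algebra $H^*(Z',\CC)$, for every $Z'$ in $\mathcal{C}$, commuting with all pullbacks by homomorphisms. It preserves a product of compatible polarizations and commutes with all endomorphisms. Hence it fixes every divisor class. It also fixes every class on a variety of CM type.

Let $K_0=\QQ(\sqrt{-d_0})$ act on $A^m\times M$. On $A^m$ the element $\sqrt{-d_0}$ acts through a matrix with entries in $K$. Let $m_\sigma$ be the multiplicity of the eigenvalue $\sqrt{-d_0}$ of the image of this matrix under $\sigma$. Then $m_\sigma+m_{\bar{\sigma}}=m$. The corresponding eigenspace in $H^1(A^m,\CC)$ is isomorphic to $\oplus_\sigma H_\sigma(A)^{m_\sigma}$, and the determinant of $\epsilon$ on it is
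\[
(-1)^{m_{\sigma_1}+m_{\bar{\sigma}_1}+m_{\sigma_2}+m_{\bar{\sigma}_2}}=(-1)^{2m}=1.
\]
The same holds for the other eigenspace. So $\epsilon$ fixes the Weil classes for $K_0$, and hence all of $\mathcal{R}(Z)$.

A non-zero rational Weil class of $Z$ has a non-zero component in every line $\wedge^4H_\sigma(Z)$, since ${\rm Aut}(\CC)$ permutes its components transitively. Now $\epsilon$ acts on $\wedge^4H_{\sigma_1}(Z)$ by $-1$.
\end{proof}

\begin{thebibliography}{MM}

\bibitem[BL]{BL} Bolognesi, M., Laterveer, R.: {\em A $9$-dimensional family of $K3$ surfaces with finite dimensional motive.\/} Preprint.

\bibitem[CM]{CM} Conte, A., Murre, J. P.: {\em The Hodge conjecture for fourfolds admitting a covering by rational curves.\/} Math. Ann. 238 (1978), 79--88.

\bibitem[D]{D} Deligne, P.: {\em Hodge cycles on abelian varieties\/} (notes by J. S. Milne). Lecture Notes in Math. 900, Springer (1982), 9--100.

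\bibitem[DM]{DM} Deligne, P., Mostow, G. D.: {\em Monodromy of hypergeometric functions and non-lattice integral monodromy.\/} Publ. Math. IH\'{E}S 63 (1986), 5--89.

\bibitem[vG]{vG} van Geemen, B.: {\em Half twists of Hodge structures of CM-type.\/} J. Math. Soc. Japan 53 (2001), 813--833.

\bibitem[K]{K} Koike, K.: {\em Algebraicity of some Weil Hodge classes.\/} Canad. Math. Bull. 47 (2004), 566--572.

\bibitem[M1]{M1} Markman, E.: {\em The monodromy of generalized Kummer varieties and algebraic cycles on their intermediate Jacobians.\/} J. Eur. Math. Soc. 25 (2023), 231--321.

\bibitem[M2]{M2} Markman, E.: {\em Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds.\/} arXiv:2502.03415.

\bibitem[M3]{M3} Markman, E.: {\em Secant sheaves on abelian $n$-folds with real multiplication and Weil classes on abelian $2n$-folds with complex multiplication.\/} Preprint (2025).

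\bibitem[Mc]{Mc} McMullen, C. T.: {\em Braid groups and Hodge theory.\/} Math. Ann. 355 (2013), 893--946.

\bibitem[Mi]{Mi} Milne, J. S.: {\em On the Hodge, Tate, and standard conjectures for abelian varieties.\/} arXiv:2612.32557.

\bibitem[MM]{MM} Miyaoka, Y., Mori, S.: {\em A numerical criterion for uniruledness.\/} Ann. of Math. 124 (1986), 65--69.

\bibitem[MZ]{MZ} Moonen, B., Zarhin, Y.: {\em Weil classes on abelian varieties.\/} J. reine angew. Math. 496 (1998), 83--92.

\bibitem[O1]{O1} OpenAI: {\em The rational Hodge conjecture for CM abelian varieties.\/} Preprint (2026), github.com/openai/math.

\bibitem[O2]{O2} OpenAI: {\em Weil classes and Hodge classes on abelian powers.\/} Preprint (2026), github.com/openai/math.

\bibitem[O3]{O3} OpenAI: {\em Algebraicity of Weil classes on split abelian eightfolds.\/} Preprint (2026), withdrawn on October 7, 2026.

\bibitem[S1]{S1} Schoen, C.: {\em Hodge classes on self-products of a variety with an automorphism.\/} Compositio Math. 65 (1988), 3--32.

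\bibitem[S2]{S2} Schoen, C.: {\em Addendum to: Hodge classes on self-products of a variety with an automorphism.\/} Compositio Math. 114 (1998), 329--336.

\bibitem[V]{V} Voisin, C.: {\em Remarks on zero-cycles of self-products of varieties.\/} Moduli of vector bundles, Lecture Notes in Pure and Appl. Math. 179, Dekker (1996), 265--285.

\bibitem[W]{W} Weil, A.: {\em Abelian varieties and the Hodge ring.\/} Collected papers, Vol. III, Springer (1980), 421--429.

\end{thebibliography}
\end{document}
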